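\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\lc}{\operatorname{lc}}
\newenvironment{proof}{\par\noindent{\bf Proof:}\ }{\hfill$\Box$\par\medskip}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{\bf Polar Varieties, Test Sequences and Deterministic Real Equation Solving: The hypersurface case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bank, Giusti, Heintz and Mbakop showed how to find a point in every connected component of a smooth compact real hypersurface at a cost polynomial in the real degree of its polar varieties. Their algorithm is non-uniform and needs generic coordinates and two oracles. Its successors are non-uniform or probabilistic.

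We give a deterministic algorithm without these requirements, for an arbitrary real hypersurface. Let $\delta$ bound the sum of the polar degrees of the irreducible components that have a real point. The bit complexity is polynomial in the degree, coefficient length and circuit size of the equation, times the smaller of $(n\delta)^{O(\log\log n\delta)}$ and $2^{O(n)}\delta^{O(1)}$. The main ingredient is an explicit test sequence for all polynomials of small polar degree.
\end{abstract}

\section{Introduction}

This article takes up the main theorem of Bank, Giusti, Heintz and Mbakop \cite{BGHM}. A polynomial $f$ of degree $d$ in $n$ variables is given by a straight-line program of length $L$. The task is to find a point in every connected component of $V=\{x\in\R^n\mid f(x)=0\}$. The classical deterministic algorithms do this in $d^{O(n)}$ steps (see \cite{BPR}).

Theorem 12 of \cite{BGHM} replaces this bound by $(nd\delta^*L)^{O(1)}$, where $\delta^*$ is the largest real degree of the polar varieties of $f$. It comes with four restrictions:
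\begin{itemize}
\item the variables must be in generic position;
\item the algorithm is a non-uniform arithmetic network;
\item it calls two oracles, one of which decides whether an arbitrary polynomial has a real zero;
\item $V$ must be non-empty and compact, and $\nabla f$ must not vanish on it.
\end{itemize}

The method has since been extended to complete intersections \cite{BGHM2} and to non-compact varieties \cite{SS,BGHP}. At a cost measured by the degrees of bipolar varieties, it also reaches the generically smooth components of singular varieties \cite{BGHLP,BGH}. Sharper arithmetic and bit estimates are given in \cite{SSp,EGS}. To our knowledge, all algorithms whose cost is governed by such degrees are non-uniform or probabilistic. They take their generic data either at random or from the correct test sequences of Heintz and Schnorr \cite{HS}, whose existence is proved by a dimension count.

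We show that small polar degrees themselves allow the generic data to be constructed. We count bit operations, since at unit cost one could imitate generic numbers by repeated squaring. Write $\mu(f)$ for the sum of the degrees of the generic polar varieties of $\{f=0\}$. Our first result (Theorem \ref{test}) is the following.

\medskip
{\em One can construct a sequence of $n^{O(1)}\delta^{O(\log\log\delta)}$ integer points, and also one of $2^{O(n)}\delta^{O(1)}$ integer points, such that every non-zero $f\in\C[X_1,\dots,X_n]$ with $\mu(f)\le\delta$ vanishes on at most a tenth of the sequence.}
\medskip

The genericity conditions needed for real solving turn out to have small polar degree again. This leads to our second and main result (Theorem \ref{main}).

\medskip
{\em Let $f\ne0$ have integer coefficients of at most $H$ bits. Suppose that the product $G$ of its distinct irreducible factors having a real zero satisfies $\mu(G)\le\delta$. Then a deterministic Turing machine finds a point in every connected component of $V$ in time
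\[
(dHL)^{O(1)}\cdot\min\big\{(n\delta)^{O(\log\log n\delta)},\ 2^{O(n)}\delta^{O(1)}\big\}.
\]
With $O(\log(n\delta)\log\log(n\delta))$ random bits, the time is $(ndHL\delta)^{O(1)}$. Under the hypotheses of \cite[Theorem 12]{BGHM} one may take $\delta=(n+d)\delta^*$.}
\medskip

All four restrictions are thus removed. The deterministic bound is polynomial when $n=O(\log\delta)$. In general it misses being polynomial by the factor $\log\log n\delta$ in the exponent, which we have not been able to eliminate.

The closest earlier constructions are the variety evasive families of Guo \cite{Guo} and of Andrews and Garg \cite{AG}. They treat all varieties of a given degree $d$, and so need at least $\binom{n+d}{d}$ points for hypersurfaces. Test sequences for sums of powers of linear forms, a different class, are given in \cite{FSS,Bh}.

Several ideas are borrowed. Weights modulo a prime come from \cite{KS}, subspaces defined by high-order vanishing from \cite{GK}, and dimension reduction in doubly logarithmically many rounds from \cite{GKM}. The proof of Theorem \ref{edges} is modelled on the fan displacement rule \cite{FS} and on tropical characteristic classes \cite{Es}. Limits of critical points of a distance function are used in \cite{RRS}, and black-box access to factors through plane sections in \cite{KT}. Lemma \ref{limit} and parts (i), (iii), (iv) of Lemma \ref{calc} belong to the classical theory of conormal varieties \cite{FT,KaS}. We include their short proofs.

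\section{Polar Varieties}

Algebraic sets and irreducibility are understood over $\C$. The degree of an algebraic set is the sum of the degrees of its components. We use freely the B\'ezout inequality $\deg(X\cap Y)\le\deg X\deg Y$, and the fact that the closure of a linear image of $X$ has degree at most $\deg X$ \cite{He}. We write $[m]=\{1,\dots,m\}$ and $\gamma_m(t)=(1,t,\dots,t^{m-1})$. A proper subspace of $\C^m$ contains $\gamma_m(t)$ for fewer than $m$ values of $t$. Logarithms are binary.

\begin{definition}
Let $0\ne f\in\C[X_1,\dots,X_n]$ have square-free part $g$. The conormal variety $\Con(f)\subset\C^{2n}$ is the closure of
\[
\{(x,\lambda\nabla g(x))\mid g(x)=0,\ \nabla g(x)\ne0,\ \lambda\in\C\}.
\]
The polar degree of $f$ is $\mu(f):=\deg\Con(f)$. Its real polar degree is $\mu^*(f):=\mu(G)$, where $G$ is the product of the distinct irreducible factors of $f$ that have a zero in $\R^n$.
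\end{definition}

The variety $\Con(f)$ has one component, of dimension $n$, for each irreducible factor of $f$. We have $\deg g\le\mu(f)$, and $\mu(f)=0$ only for constants. Affine changes of coordinates and dummy variables do not affect $\mu$.

\begin{proposition}\label{compare}
Let $n\ge2$ and let $f\in\Q[X_1,\dots,X_n]$, of degree $d$, be a regular equation of a non-empty compact $V$. Let $\delta^*$ be the largest real degree, in the sense of \cite{BGHM}, of its polar varieties in generic coordinates. Then $\mu^*(f)\le(n+d)\delta^*$.
\end{proposition}

\begin{proof}
Let $g$ be an irreducible factor of $G$. Let $W_i(g)$ be the closure of the set of smooth points of $\{g=0\}$ where $\partial_1g=\dots=\partial_ig=0$. The numbers $\deg W_i(g)$, $0\le i<n$, are the bidegrees of the closure in $\PP^n\times\PP^{n-1}$ of the graph of the Gauss map. The degree of a bihomogeneous cone is the sum of its bidegrees, so $\mu(g)=\sum_i\deg W_i(g)$.

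Since $f$ is regular on $V$, the real zero set of $g$ is open and closed in $V$ and meets no other factor. Every real direction is normal to this compact set, so the Gauss map of $g$ is dominant. By Bertini's theorem, $W_i(g)$ is irreducible for $i\le n-2$. It contains the real zero of $g$ at which $X_n$ is maximal, and this point is smooth on the polar variety of $f$ by \cite[Proposition 3]{BGHM}.

Hence, for $i\le n-2$, the $W_i(g)$ are distinct components of the real part of that polar variety, and $\sum_g\deg W_i(g)\le\delta^*$. Finally, $\deg W_{n-1}(g)\le(d-1)\deg W_{n-2}(g)$.
\end{proof}

We shall use the following consequence of the theorem on the dimension of intersections.
\begin{itemize}
\item[(P)] Let $\mathcal N\subset\C\times\C^m$ have pure dimension $k+1$, with first coordinate $t$. If $k$ equations have an isolated solution on the fibre $t=0$, then on the fibres with $t$ small they have isolated solutions tending to it.
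\end{itemize}

\begin{lemma}\label{limit}
Let $F\in\C[t,X]$, $F_t:=F(t,\cdot)$ and $F_0\neq0$. Let $\Sigma$ be the set of limits of points of $\Con(F_t)$ as $0\ne t\to0$. Then $\Sigma$ is algebraic, is empty or of pure dimension $n$, and contains $\Con(F_0)$. Moreover $\deg\Sigma\le\mu(F_t)$ for small $t\ne0$.
\end{lemma}

\begin{proof}
We may assume $F$ square-free. Let $\mathcal N$ be the closure of the set of $(t,x,\lambda\nabla_xF)$ with $F=0$ and $\nabla_xF\ne0$. Its components have dimension $n+1$ and dominate the $t$-line. Its general fibre is $\Con(F_t)$ and its fibre over $0$ is $\Sigma$. The degree bound follows from (P), applied to $n$ general affine equations.

Let $x$ be a general point of a component of $\{F_0=0\}$. Take general coordinates $(X',X_n)$ and write $\Res_{X_n}(F,\partial_nF)=t^aD(t,X')$ with $t\nmid D$. Then $D(0,x')\ne0$. So the roots $X_n$ of $F$ near $x_n$, being bounded, are holomorphic functions of $(t^{1/e},X')$ for some $e$. At $t=0$ they parametrize the component. Their gradients converge as $t\to0$, which gives $\Con(F_0)\subset\Sigma$.
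\end{proof}

For $w\in\R^n$, the initial form $f_w$ is the sum of the terms of $f$ whose exponent $\alpha$ minimizes $w\cdot\alpha$. Examples are the form of highest degree and the leading coefficient in one variable.

\begin{lemma}\label{calc}
Let $f\ne0$.
\begin{itemize}
\item[(i)] Initial forms of $f$, and non-zero polynomials obtained from $f$ by affine substitutions, have polar degree at most $\mu(f)$.
\item[(ii)] If $f(X',T)$ is square-free and involves $T$, then $\mu(\Res_T(f,\partial_Tf))\le\mu(f)^2+\mu(f)$.
\item[(iii)] If $f$ vanishes on an affine subspace $p+U$, then $(p,\xi)\in\Con(f)$ for some $\xi\ne0$ annihilating $U$.
\item[(iv)] If a real $C^1$ function $\varphi$ on $\C^n$ has a local minimum on $\{f=0\}$ at $z$, and $d\varphi(z)=\operatorname{Re}(\zeta\cdot dz)$, then $(z,\zeta)\in\Con(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Every initial form arises from an integer weight $w$. Apply Lemma \ref{limit} to $f(t^{w_1}X_1,\dots,t^{w_n}X_n)$, divided by the appropriate power of $t$. A non-zero restriction to a subspace is an initial form in suitable coordinates.

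(ii) Let $c$ be the leading coefficient of $f$ and $T_1,\dots,T_e$ its roots. Up to sign, the resultant $R$ is the restriction to $S=0$ of the polynomial
\[
D(X',S)=c^{2e-1}\prod_{j\ne k}(S-T_j+T_k).
\]
By (i) it suffices to bound $\mu(D)$. The factors of $D$ that divide $c$ contribute at most $\mu(f)$. The others define closures of graphs $S=T_j-T_k$. Consider the linear section
\[
Y=\{((x,T;\xi,\sigma),(x',T';\xi',\sigma'))\in\Con(f)^2\mid x=x',\ \sigma=-\sigma'\}.
\]
Over $R\ne0$ it is locally a union of sheets with coordinates $(x,\sigma)$, one for each pair $(j,k)$. The linear map $(x,T-T';\xi+\xi',\sigma)$ sends such a sheet onto the conormal bundle of the corresponding graph. So the remaining factors contribute at most $\deg Y\le\mu(f)^2$.

(iii) Choose coordinates $(X',X'')$ with $p+U=\{X''=0\}$. The lowest form $f_0$ of $f$ in $X''$ has positive degree. Thus, for general $x'$, there is $(x',x'';\xi',\xi'')\in\Con(f_0)$ with $\xi''\ne0$. By Lemma \ref{limit} it is a limit of points $(x'_j,x''_j;\xi'_j,\xi''_j)$ such that $(x'_j,t_jx''_j;t_j\xi'_j,\xi''_j)\in\Con(f)$ and $t_j\to0$. Hence $(x',0;0,\xi'')\in\Con(f)$. Normalize $\xi''$ and let $(x',0)$ tend to $p$.

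(iv) We may assume $\zeta\ne0$. Let $f_0=\lim t^{-m}f(z+tX)$ be the lowest form of $f$ at $z$. By Hurwitz's theorem, every zero $v$ of $f_0$ is a limit of vectors $(z_j-z)/t_j$ with $f(z_j)=0$ and $t_j\downarrow0$. Therefore $\operatorname{Re}(\zeta\cdot v)\ge0$. As $\{f_0=0\}$ is a complex cone of dimension $n-1$, it is the hyperplane $\zeta\cdot v=0$. So $(0,\zeta)\in\Con(f_0)$, and Lemma \ref{limit} gives $(z,\zeta)\in\Con(f)$.
\end{proof}

For $e\in\C^n$, let $\lc_ef$ be the leading coefficient of $f(X+se)$ with respect to $s$. For this initial form, Lemma \ref{calc}(i) can be improved by a factor of two.

\begin{lemma}\label{half}
If $g$ is irreducible and its derivative along $e$ is not zero, then $\mu(\lc_eg)\le\mu(g)/2$.
\end{lemma}

\begin{proof}
Take coordinates $(X',Y)$ with $e=\partial/\partial Y$, and write $g=c(X')Y^a+\cdots$ with $a\ge1$. Apply Lemma \ref{limit} to $F=t^ag(X',Y/t)$, so that $F_0=cY^a$ and $\deg\Sigma\le\mu(g)$. Let $\eta$ be the coordinate dual to $Y$, and let $h$ be an irreducible factor of $c$. Then $\Sigma$ contains $\Con(h)\times\{\eta=0\}$. It suffices to show that it also contains $\Con(h)\times\{Y=0\}$, since both have dimension $n$ and degree $\mu(h)$.

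Near a general point of $\{h=0\}$, use local coordinates $(h,x'')$. The roots $Y=y$ of $g$ are meromorphic in $(\rho,x'')$, where $h=\rho^k$ for some $k$. As $h\nmid g$, one of them has a pole:
\[
y=\rho^{-q}u(\rho,x''),\qquad q\ge1,\quad u(0,x'')\ne0.
\]
The hypersurface $F_t=0$ contains the graph $Y=ty$, whose conormal vectors are $\eta(dY-t\,dy)$. Put $t=\kappa\rho^{q+k}$ and let $\rho\to0$. Then $Y\to0$, and the conormal vector tends to
\[
\eta\big(dY+\kappa(q/k)\,u(0,x'')\,dh\big).
\]
Since $\eta$ and $\kappa\ne0$ are arbitrary, these limits are dense in $\Con(h)\times\{Y=0\}$.
\end{proof}

\begin{theorem}\label{edges}
The edges of the Newton polytope of $f\ne0$ have at most $4n3^{n-1}\mu(f)^2$ different directions.
\end{theorem}

\begin{proof}
For a polynomial $g$, let $E(g)\subset\Q^n$ be spanned by the differences of its exponents. On conormal varieties put $\lambda_i=x_i\xi_i$.

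{\em Step 1: if $g$ is irreducible and not a monomial, then $\lambda$ maps $\Con(g)$ dominantly to $E(g)\otimes\C$.} This is a known property of the logarithmic Gauss map. The image lies in $E(g)\otimes\C$ by Euler's identity. Let $k$ be its dimension, and $A$ the annihilator of its tangent space at a general point. Differentiating $\sum\lambda_i\,dx_i/x_i=0$ gives $\sum d\lambda_i\wedge dx_i/x_i=0$. Hence a general fibre, which has dimension $n-k$, is locally a coset of $\exp A$. The fibre is algebraic, so $A$ is defined over $\Q$ and therefore does not vary. Thus $\{g=0\}$ is invariant under $\exp A$. This gives $A\perp E(g)$ and $k\ge\dim E(g)$.

By symmetry it suffices to bound by $4\cdot3^{n-1}\mu(f)^2$ the number of edge directions $v$ with $v_n\ne0$. Fix $\omega\in\Z^{n-1}$ orthogonal to none of the finitely many non-zero spaces $E(f_w)\cap E(f_{w'})\cap(\Q^{n-1}\times0)$.

A {\em configuration} for $v$ consists of $w,w'\in\Q^n$, irreducible factors $g$ of $f_w$ and $g'$ of $f_{w'}$, and a set $I\subset[n-1]$, such that
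\[
v\in E(g)\cap E(g'),\qquad w_i-w_i'=\omega_i\ \ (i<n),\qquad w_i=0\ \ (i\in I).
\]
Write $E=E(g)$ and $E'=E(g')$. The vector $w-w'$ is orthogonal to $E(f_w)\cap E(f_{w'})$, so the choice of $\omega$ forces this space to be $\Q v$. In particular $E\cap E'=\Q v$, and $(w,w')$ determines the direction of $v$.

{\em Step 2: there is a configuration with $(E+E')\oplus\Q^I=\Q^n$.} The weights selecting an edge of direction $v$ form an open cone in $v^\perp$, and $v^\perp$ projects bijectively to the first $n-1$ coordinates. So configurations with $I=\emptyset$ exist. Choose one for which $M=E+E'+\Q^I$ has maximal dimension, and suppose that $0\ne u\in\Q^n$ is orthogonal to $M$.

Let $J$ be the set of $s\in\R$ with $g\mid f_{w+su}$ and $g'\mid f_{w'+su}$. It contains $0$, and it is open because $g$ and $g'$ are $u$-homogeneous. Let $s_0$ be a boundary point of $J$; it is rational. Then $g$ divides a $(\pm u)$-initial form of an irreducible factor $g_0$ of $f_{w+s_0u}$, so $E\subset E(g_0)$. Likewise we obtain $g_0'$. These data form a configuration, so by maximality $E(g_0)$ and $E(g'_0)$ lie in $M$. Then $g_0$ and $g'_0$ are $u$-homogeneous, and so equal $g$ and $g'$ up to scalars. Hence $s_0\in J$, and therefore $J=\R$.

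Since $u\perp v$, we have $u_j\ne0$ for some $j<n$. Choose $s$ with $w_j+su_j=0$ and add $j$ to $I$. This enlarges $M$, a contradiction. Thus $M=\Q^n$, and we shrink $I$ to make the sum direct.

{\em Step 3: counting.} Consider the following $2n$ functions of two points $(x,\xi)$, $(x',\xi')$:
\[
\lambda_n,\quad\lambda_n',\quad\lambda_i-\lambda_i'\ \ (i<n,\ i\notin I);\qquad x_i/x_i'\ \ (i<n),\quad x_i\ \ (i\in I).
\]
We claim that they define a dominant map $\Phi_I$ from $\Con(g)\times\Con(g')$ to $\C^{2n}$. The first group is injective on $E\times E'$, hence bijective since $\dim E+\dim E'=n+1-|I|$. By Step 1 it is dominant. The tori with Lie algebras $E^\perp$ and $E'^\perp$ act on the two factors and fix $\lambda,\lambda'$. They act on the second group through the linear map
\[
(u,u')\longmapsto\big((u_i-u_i')_{i<n},\,(u_i)_{i\in I}\big).
\]
An element of the kernel has $u=u'$, because both lie in $v^\perp$, and then $u\perp M$. So the map is injective, and bijective by dimension. This proves the claim.

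Fix a general $c\in\C^{2n}$ and a small $t>0$. On $\Con(f)^2$ consider the system $S_I(t)$ obtained from $\Phi_I=c$ by multiplying the prescribed value of $x_i/x_i'$ by $t^{\omega_i}$. It does not depend on $v$. The substitution
\[
x_i=t^{w_i}y_i,\quad \xi_i=t^{-w_i}\zeta_i,\quad x'_i=t^{w'_i}y'_i,\quad \xi'_i=t^{-w'_i}\zeta'_i
\]
turns it back into $\Phi_I=c$. By Lemma \ref{limit}, with a root of $t$ as parameter, the rescaled variety tends to a variety of dimension $2n$ containing $\Con(g)\times\Con(g')$. There $\Phi_I=c$ has an isolated solution with all $y_i,y'_i\ne0$. By (P), the system $S_I(t)$ has an isolated solution with $|x_i|\asymp t^{w_i}$ and $|x'_i|\asymp t^{w'_i}$.

Different directions thus give different solutions. The system consists of $n+1-|I|$ quadratic equations and some linear ones, so it has at most $2^{n+1-|I|}\mu(f)^2$ isolated solutions. The sum over all $I$ is $4\cdot3^{n-1}\mu(f)^2$.
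\end{proof}

The next two lemmas serve to reduce the number of variables. Random choices are always uniform and independent.

\begin{lemma}\label{escape}
Let $r\ge2$, and let $Z\subset\C^{v\times r}$ be an algebraic set of degree at most $\delta$ and codimension greater than $r^6$. Choose $\beta_1,\dots,\beta_s\in[r^3]$ at random. Let $U$ be the space of matrices whose rows lie in the span $U_0$ of the $\gamma_r(\beta_j)$. Then $U\subset Z$ with probability at most $\delta r^{-s}$.
\end{lemma}

\begin{proof}
Passing to the tangent cone at $0$, we may assume that $Z$ is a cone. All the spaces $U$ are stable under $GL_v$. By Borel's fixed point theorem, the closure of the $GL_v$-orbit of a component of $Z$ in the Chow variety contains a cycle fixed by the lower triangular group. This cycle has the same dimension and degree, and it contains every $U$ that the component contains. So we may assume that each component $Z'$ of $Z$ is stable under adding multiples of a row to later rows.

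Put $b=r^4$; the hypothesis implies $v>rb$. Let $\rho_i$ be the rank of the first $i$ rows of a general matrix in $Z'$. If $\rho_{rb}=r$, the later rows are arbitrary and $Z'$ has codimension at most $r^6$. Hence $\rho_{rb}<r$, and $\rho_a=\rho_{a+b}=\rho<r$ for some $a$.

Let $Y$ be the closure, in the Grassmannian of $\rho$-spaces in $\C^r$, of the set of spans of the first $a$ rows of general matrices in $Z'$. The projection of $Z'$ to the next $b$ rows has closure $Z''=\bigcup_{K\in Y}K^b$. Since $b\ge r$, the inclusion $U\subset Z'$ implies $U_0\subset K$ for some $K\in Y$.

Let $k=\dim Y\le r^2$, and let $\mathcal Q$ be the universal quotient bundle. The bundle with fibres $K^b$ maps birationally onto $Z''$, so $\deg Z''=\int_Yc(\mathcal Q)^b$. As $\mathcal Q$ is globally generated, every monomial in its Chern classes has non-negative degree on $Y$ \cite[Section 12.1]{Fu}. Therefore, in the Pl\"ucker embedding,
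\[
\deg Z'\ \ge\ \deg Z''\ \ge\ \binom bk\deg Y\ \ge\ r^{2k}\deg Y.
\]

Give an irreducible variety $Y'$ the weight $r^{2\dim Y'}\deg Y'$. The varieties $Y$ have total weight at most $\delta$. Now impose the conditions $\gamma_r(\beta_j)\in K$ one after another. They are linear in Pl\"ucker coordinates. On a given irreducible variety, the condition holds identically with probability at most $r^{-2}$. Otherwise it defines a linear section of a proper hyperplane section, so the weight is divided by at least $r^2$. Each step thus multiplies the expected total weight by at most $2r^{-2}\le r^{-1}$. A non-empty variety has weight at least $1$, and the lemma follows.
\end{proof}

\begin{lemma}\label{avoid}
View $\xi\in\PP^{n-1}$, $n\ge2$, as the polynomial $\xi\cdot\gamma_n(t)$. Let $X\subset\PP^{n-1}$ have dimension less than $c$ and degree at most $\delta$. Let $r\ge2$ and $m=2rc^3$, and choose $\beta_1,\dots,\beta_s\in[2rcn]$ at random. The probability that some $\xi\in X$ vanishes to order at least $m$ at every $\beta_j$ is at most $\delta r^{-s}$.
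\end{lemma}

\begin{proof}
Let $L^a_t$ be the linear space of polynomials vanishing to order at least $a$ at $t$. It suffices to prove, for irreducible $X$, that the mean of $\deg(X\cap L^m_\beta)$ is at most $\deg X/r$.

Put $I_a=\{(\xi,t)\in X\times\C\mid\xi\in L^a_t\}$. Call a component of $I_a$ vertical if $t$ is constant on it, and horizontal otherwise. In the embedding of bidegree $(1,n-1)$, the variety $X\times\PP^1$ has degree at most $cn\deg X$, and $I_m$ is cut out by linear equations. So the vertical components of $I_m$ contribute at most $\deg X/(2r)$ to the mean.

For a horizontal component $J$, let $\alpha(J)$ be the degree of its general fibre. It bounds the degree of every fibre. Put $b=2rc^2$, so that $m=cb$. A horizontal component of $I_m$ lies in a chain of components of
\[
I_{cb}\subset I_{(c-1)b}\subset\dots\subset I_0.
\]
These $c+1$ varieties have dimensions in $[c]$, so two consecutive ones coincide. Hence it lies in a common component $J$ of $I_a$ and $I_{a+b}$, for one of $c$ values of $a$. The horizontal components of $I_m$ contained in $J$ contribute at most $\alpha(J)$ in total. We claim that, for fixed $a$ and fixed $\dim J$,
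\begin{equation}\label{window}
\sum_J\alpha(J)\le\deg X/b .
\end{equation}
The horizontal contribution is then at most $c^2\deg X/b=\deg X/(2r)$, as required.

To prove (\ref{window}), cut $X$ by $\dim J-1$ general hyperplanes. This gives a variety $X'$ of some pure dimension $k$, and turns each $J$ into a curve. Over a general $t$, these curves provide $\sum\alpha(J)$ distinct isolated points of $X'\cap L^a_t$. Each lies on a holomorphic arc $t'\mapsto\xi(t')\in X'\cap L^{a+b}_{t'}$. The arc is not constant, since a non-zero polynomial has finitely many roots. So it is immersed at the general value $t$.

Let $\ell=(\ell_1,\dots,\ell_k)$ be general linear combinations of the equations of $L^a_t$. Our points are isolated in $X'\cap\{\ell=0\}$, and their multiplicities add up to at most $\deg X$. Work in an affine chart around one of them, of multiplicity $e$. Let $y$ be an affine function with a simple zero along the arc at $t'=t$. The germ of $\ell$ on $X'$ is finite of degree $e$, so
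\[
y^e+A_1(\ell)y^{e-1}+\dots+A_e(\ell)=0
\]
with holomorphic functions $A_i$ vanishing at $0$. Along the arc we have $\ell=O((t'-t)^b)$, because $\xi(t')$ has a root of order $a+b$ at $t'$. Hence $e\ge b$, which proves (\ref{window}).
\end{proof}

We close this section by relating real points to conormal varieties. Let $g$ be irreducible and let $\bar g$ be its complex conjugate. Let $M_g$ be the set of $(K,x,y,\xi,\eta)\in\C\times(\C^n)^4$ with
\[
(x+\ii y,\ \xi-\ii\eta)\in\Con(g),\qquad(x-\ii y,\ \xi+\ii\eta)\in\Con(\bar g).
\]
It is irreducible, of dimension $2n+1$ and degree $\mu(g)^2$. On it we define
\[
\pi=(K,a,b):=(K,\ x+\xi,\ Ky+\eta),\qquad
\psi:=a\cdot x+b\cdot y-\tfrac12\,x\cdot x-\tfrac K2\,y\cdot y .
\]

\begin{proposition}\label{crit}
\begin{itemize}
\item[(i)] If $z_0$ is a smooth point of $\{g=0\}$, then $\pi$ is a local isomorphism at $(1,\operatorname{Re}z_0,\operatorname{Im}z_0,0,0)$.
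\item[(ii)] There is an irreducible polynomial $\Psi_g(K,a,b,T)$ involving $T$, with $\mu(\Psi_g)\le24(n+1)^2\mu(g)^2$, such that on $M_g$, for $T=\psi$,
\[
\Psi_g=0,\qquad \partial_{a_j}\Psi_g+x_j\,\partial_T\Psi_g=0\quad(1\le j\le n).
\]
\item[(iii)] Let $a,b\in\R^n$, and let $C$ be a connected component of the real zero set of $g$. There are points of $M_g$ with $\pi=(K,a,b)$ and $K\to+\infty$ whose $x$-coordinates converge to a point of $C$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) With $K=1$ fixed, the differential adds a tangent vector and a normal vector of the real manifold $\{g=0\}\subset\R^{2n}$, both complexified. This is an isomorphism.

(ii) By (i), the image of $(\pi,\psi)$ is dense in an irreducible hypersurface $\Psi_g=0$ whose equation involves $T$. Since $\xi\cdot dx+\eta\cdot dy=0$ on $M_g$,
\[
d\psi=x\cdot da+b\text{-term}-\tfrac12(y\cdot y)\,dK,\qquad\text{the $b$-term being }y\cdot db .
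\]
This gives the identities. It also shows that $\Con(\Psi_g)$ is the closure of the set of points
\[
(\pi,\ \psi;\ \sigma\chi,\ -\sigma x,\ -\sigma y,\ \sigma),\qquad\chi=\tfrac12\,y\cdot y,\quad\sigma\in\C .
\]
The variety of all $(K,\sigma;\,x,y,\xi,\eta,\psi,\chi)$ has dimension $2n+2$ and degree at most $6\mu(g)^2$. The displayed coordinates are affine in each of its two groups of variables, and the first group has two members. The degree of the Segre embedding therefore gives
\[
\mu(\Psi_g)\le6\mu(g)^2\sum_{j\le2}\binom{2n+2}{j}\le24(n+1)^2\mu(g)^2 .
\]

(iii) The points of $C$ nearest to $a$ form a compact set $C_0$. Choose a compact neighbourhood $B\subset\C^n$ of $C_0$ that meets no other connected component of the real zero set of $g$. Let $z_K=x+\ii y$ minimize
\[
\tfrac12|x-a|^2+\tfrac K2|y|^2-b\cdot y
\]
on $B\cap\{g=0\}$. Comparison with a point of $C_0$ shows that $y\to0$ as $K\to+\infty$, and that every accumulation point of $z_K$ lies in $C_0$. So $z_K$ is interior to $B$ for large $K$. By Lemma \ref{calc}(iv), $(K,x,y,a-x,b-Ky)\in M_g$. Take a convergent subsequence.
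\end{proof}

\section{Algorithms and Complexity}

We can now prove the first of our two results.

\begin{theorem}\label{test}
For $n\ge1$ and $\delta\ge4$ there is a finite sequence $\mathcal T(n,\delta)$ of points of $\Z^n$ such that every non-zero $f\in\C[X_1,\dots,X_n]$ with $\mu(f)\le\delta$ vanishes on at most a tenth of its terms. It can be chosen in either of two ways.
\begin{itemize}
\item[(a)] The whole sequence is computable in time $2^{O(n)}\delta^{O(1)}$.
\item[(b)] Its length is $n^{O(1)}\delta^{O(\log\log\delta)}$, and each term is computable from its index in time $(n\delta)^{O(1)}$.
\end{itemize}
\end{theorem}

\begin{proof}
We describe a random point, using choices that do not depend on $f$. The sequence lists the outcomes of all possible choices.

(a) We may assume $f$ square-free, so $\deg f\le\delta$. Let $N=4n3^{n-1}\delta^2$, and let $p$ be the least prime above $100nN$. Choose $\beta\in[p]$ and $t\in[100\delta p]$. Let $w_i\in\{0,\dots,p-1\}$ be the residue of $\beta^{i-1}$, and output $(t^{w_1},\dots,t^{w_n})$.

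An edge vector of the Newton polytope is non-zero modulo $p$. So it is orthogonal to $w$ for fewer than $n$ values of $\beta$. By Theorem \ref{edges}, with probability at least $99/100$ no edge is orthogonal to $w$. Then $f_w$ is a monomial, and $f(T^{w_1},\dots,T^{w_n})$ is a non-zero polynomial of degree at most $\delta p$. The total probability of failure is at most $2/100$.

(b) We make random linear substitutions until $O(\log\delta)$ variables remain, and then apply (a). As long as the polynomial stays non-zero, its polar degree stays at most $\delta$, by Lemma \ref{calc}(i).

{\em First stage.} Suppose $n>n_0:=(100\log\delta)^{40}$. Put
\[
r=\lfloor n^{1/20}\rfloor,\quad v=\lceil n/r\rceil,\quad c=r^6,\quad m=2rc^3,\quad s=\lceil\log\delta/\log r\rceil+1,
\]
and add dummy variables so that there are $vr$ of them. For $x\in\C^{vr}$ let
\[
X_x=\{\xi\in\PP^{vr-1}\mid(x,\xi)\in\Con(f)\}.
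\]
Fix a general projective subspace $\Lambda$ of codimension $c$, and let $Z=\{x\mid X_x\cap\Lambda\ne\emptyset\}$. This set is closed and has codimension greater than $c$. It is the projection of some components of a linear section of $\Con(f)$, so $\deg Z\le\delta$.

Choose $U$ as in Lemma \ref{escape}. Except with probability $1/r$, it contains a point $x\notin Z$. Then $\dim X_x<c$ and $\deg X_x\le\delta$. Choose new numbers $\beta_j$ as in Lemma \ref{avoid}, and let $U'$ be spanned by the derivatives $\gamma^{(i)}_{vr}(\beta_j)$, for $0\le i<m$ and $j\in[s]$. Except with probability $1/r$, no element of $X_x$ annihilates $U'$. By Lemma \ref{calc}(iii), $f$ then does not vanish identically on $x+U'$, and hence not on $U+U'$.

We substitute the linear parametrization of $U+U'$ given by its generators. Their number is
\[
s(v+m)\le4sn/r\le n^{39/40}.
\]
This round has $(n\delta)^{O(1)}$ possible outcomes. We repeat it until at most $n_0$ variables remain.

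Let $n_1>n_2>\cdots$ be the numbers of variables entering the rounds. They exceed $200^{40}$ and decrease by a factor of at least $200$. So the failure probabilities add up to at most $\sum4n_i^{-1/20}<1/100$. Since $\sum\log n_i=O(\log n)$, the rounds with $n_i\ge\delta$ have $n^{O(1)}$ outcomes together. There are $O(\log\log\delta)$ other rounds, each with $\delta^{O(1)}$ outcomes.

{\em Second stage.} Now $n\le n_0$. Choose $\beta_1,\dots,\beta_k\in[4n]$ and put $e_j=\gamma_n(\beta_j)$, $f_0=f$ and $f_j=\lc_{e_j}f_{j-1}$. For each irreducible factor of $f_{j-1}$, the derivative along $e_j$ vanishes with probability at most $1/4$. As $\lc_{e_j}$ is multiplicative, Lemma \ref{half} shows that each step multiplies the expected polar degree by at most $5/8$. For a suitable $k=O(\log\delta)$, the polynomial $f_k$ is therefore a non-zero constant with probability at least $99/100$.

If $f_j$ is not identically zero on a subspace $A$, then $f_{j-1}$ is not identically zero on $A+\C e_j$. Hence $f(Y_1e_1+\dots+Y_ke_k)\ne0$. This stage has $(4n_0)^k=\delta^{O(\log\log\delta)}$ outcomes at most.

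Finally we apply (a) in $k$ variables, at cost $\delta^{O(1)}$. The total probability of failure is at most $4/100$. All substitutions are given by integer matrices of polynomial bit size, so each point is computed in polynomial time.
\end{proof}

From now on $n\ge2$, and $f\in\Z[X_1,\dots,X_n]$ is non-zero, of degree at most $d$, with coefficients of at most $H$ bits and with $\mu^*(f)\le\delta$, where $\delta\ge2$. It is given by a division-free straight-line program of length at most $L$ with constants $0,\pm1$. As in \cite{BGHM}, the bounds are known to the algorithm. Running the program modulo a large power of $2$ evaluates $f$ at integer points in polynomial time. This is the only access to $f$ that we use.

A finite subset of $\R^n$ is {\em encoded} by a list of tuples $(q,p_1,\dots,p_n)$ in $\Q[T]$ with $q\neq0$. It is the union of the sets $\{(p_1(t),\dots,p_n(t))\mid t\in\R,\ q(t)=0\}$.

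Call $(p,v)$ {\em transversal} to a square-free polynomial $P$ if $P(p)\ne0$ and $P(p+sv)$ has $\deg P$ distinct roots. Let $\Omega$ be the square-free part of $\prod_g\Res_T(\Psi_g,\partial_T\Psi_g)$, where $g$ runs over the irreducible factors of $G$. With $D:=24(n+1)^2\delta^2$, Proposition \ref{crit} and Lemma \ref{calc} give
\begin{equation}\label{omega}
\deg\Psi_g\le D,\qquad\mu(\Omega)\le2D^2 .
\end{equation}
The polynomials $G$, $\Psi_g$ and $\Omega$ occur only in the analysis.

\begin{lemma}\label{trial}
There is a deterministic procedure which, given $f$, vectors $p,v\in\Z^n$ and vectors $u^*,\nu\in\Z^{2n+1}$, encodes a finite subset of $V$. Its time is polynomial in $n,d,H,L,\delta$ and the bit size of the four vectors. If $(p,v)$ is transversal to $G$ and $(u^*,\nu)$ is transversal to $\Omega$, this subset meets every connected component of $V$.
\end{lemma}

\begin{proof}
If $f(p+sv)$ is the zero polynomial, the output is empty. Otherwise we carry out the five steps below for each of its roots $\theta$, putting $z_0=p+\theta v$. We compute in $\mathbb F=\Q(\ii,\theta,\bar\theta)$, a field of degree at most $2d^2$ that can be constructed in polynomial time using \cite{LLL}.

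We analyse the case in which both pairs are transversal and $g(z_0)=0$ for an irreducible factor $g$ of $G$. In all other cases the same computation is attempted. It is abandoned if an operation fails or if the polynomial time bound is exceeded.

The factors of $f$ not dividing $G$ have no real zero. So at the start:
\begin{itemize}
\item[$(*)$] $f(p+sv)\not\equiv0$, and $g(p+sv)$ has $\deg g$ distinct roots for every irreducible $g\mid G$.
\end{itemize}
In particular, every such $g$ is reached by some $\theta$.

{\em Step 1: a local equation.} Let $\sigma$ be the analytic germ at $z_0$ defined by $g(z+\sigma(z)v)=0$ and $\sigma(z_0)=0$. It is a regular local equation of $\{g=0\}$. We need the values of its homogeneous Taylor components $\sigma_j$ at integer vectors $y$.

Interpolate $f(p+sv+ty)$ and compute its square-free part $f^\flat(s,t)$. The series
\[
s=\theta+\sum_{j\ge1}\sigma_j(y)t^j
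\]
is a root of $f^\flat$. If $f^\flat(s,0)$ is square-free, Hensel lifting computes this series.

Otherwise we change $p$. For all but at most $2d^2$ values $t_0$, the polynomial $f^\flat(s,t_0)$ is non-zero and has $\deg_sf^\flat$ distinct roots. Replace $p$ by $p+t_0y$ for such an integer $t_0$. A move of this kind never decreases the number of distinct roots of $f(p+sv)$, and in the present case it increases it. It also preserves $(*)$. Indeed, $g(p+sv+ty)$ has constant leading coefficient in $s$ and is square-free at $t=0$, so it divides $f^\flat$.

By $n$ further moves along the coordinate axes we bring $p$ into $\{0,\dots,2d^2\}^n$. Then we restart the whole procedure. There are at most $d$ restarts, and in the last run all requested values $\sigma_j(y)$ are obtained correctly.

{\em Step 2: a power series.} Let $\ell\in\Z^n$ be one of the linear forms listed in Step 5. Put $u_0=(1,\operatorname{Re}z_0,\operatorname{Im}z_0)$ and
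\[
A(\tau)=u_0+\tau_1(u^*-u_0)+\tau_2\nu+\tau_3(1,0,0)+\tau_4(0,\ell,0).
\]
By Proposition \ref{crit}(i), $\pi^{-1}(A(\tau))$ is a vector of power series in four variables. We compute it, and with it $\psi(\tau)$, up to degree $D^2$.

To do so, write $M_g$ locally as
\[
\sigma(x+\ii y)=\bar\sigma(x-\ii y)=0,\qquad\xi-\ii\eta=\lambda\nabla\sigma,\qquad\xi+\ii\eta=\lambda'\nabla\bar\sigma,
\]
and solve $\pi=A(\tau)$ degree by degree. Each degree requires linear systems with one fixed invertible matrix. It also requires the substitution of truncated series into the $\sigma_j$, their first derivatives and their conjugates. If a primitive element of $\mathbb F$ is treated as one more variable, these substitutions are interpolation problems in a bounded number of variables. Step 1 supplies the values.

All coefficients have polynomial bit size. Indeed, by Gelfond's inequality \cite{BG} the factor $g$ has logarithmic height $(ndH)^{O(1)}$. Both $\sigma$ and $\pi^{-1}\circ A$ are defined by polynomial systems, built from $g$ and $\bar g$, of polynomial degree and logarithmic height, with invertible Jacobian at the base point. The method of majorants, applied at every place, bounds the logarithmic height of their Taylor coefficients of order $j$ by a polynomial in $j$ and these data.

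{\em Step 3: its minimal polynomial.} The equation $\Psi_g=0$ defines a connected unramified covering of $\{\Omega\ne0\}$. By Zariski's theorem \cite[Chapter 4]{Di}, a line meeting $\{\Omega=0\}$ in $\deg\Omega$ distinct points induces a surjection between the fundamental groups of the complements. Hence $\Psi_g(u^*+\tau_2\nu,T)$ is irreducible over $\C(\tau_2)$, and it has full degree in $T$. Consequently
\[
\Psi_g(A(\tau),T)=c(\tau)\,Q(\tau,T)
\]
with $Q$ irreducible of degree at most $D$, and $Q(\tau,\psi(\tau))=0$. Since $\Omega(u^*)\ne0$, we have $c(1,0,0,0)\ne0$, and $Q(1,0,0,0,T)$ is square-free of full degree.

Suppose $\deg Q'\le D$ and $Q'(\tau,\psi(\tau))$ vanishes to order greater than $D^2$. Then $Q\mid Q'$. Otherwise the resultant of $Q$ and $Q'$ in $T$ would be a non-zero polynomial of degree at most $D^2$ vanishing to higher order. So $Q$ is, up to a scalar, the non-zero $Q'$ of least degree. We find it by linear algebra over $\mathbb F$.

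{\em Step 4: the limit.} Put $\tau=(1,0,\kappa,0)$ in $Q$ and its derivatives, and form
\[
R(\kappa,S)=\Res_T\big(Q,\ S\,\partial_TQ+\partial_{\tau_4}Q\big).
\]
This is not zero, because $Q$ and $\partial_TQ$ remain coprime. By Proposition \ref{crit}(ii), $R(\kappa,\ell\cdot x)=0$ at every point of $M_g$ over $u^*+\kappa(1,0,0)$, provided that $c(1,0,\kappa,0)\ne0$. This excludes only finitely many $\kappa$.

Let $q_\ell\in\Q[S]$ be the norm of the leading coefficient of $R$ with respect to $\kappa$. It is non-zero and has degree at most $B:=2d^2D$. By Proposition \ref{crit}(iii), every connected component of the real zero set of $g$ contains a point $x^*$, independent of $\ell$, with $q_\ell(\ell\cdot x^*)=0$.

{\em Step 5: the points.} We use the forms
\[
X_j\quad\text{and}\quad X_1+kX_2+\dots+k^{j-1}X_j,\qquad j\in[n],\ k\in[nB^2].
\]
Let $P_j\subset\C^j$ be defined by the equations $q_\ell(\ell\cdot x)=0$ for those forms that involve only $X_1,\dots,X_j$. Any $B+1$ points of $\C^j$ are separated by one of these forms, so $\#P_j\le B$.

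We have $P_j\subset P_{j-1}\times\{q_{X_j}=0\}$. So univariate parametrizations of $P_1,\dots,P_n$ by separating integer linear forms are obtained successively, by resultants and greatest common divisors. Their bit size stays polynomial, because every coordinate is a root of some $q_{X_j}$.

For $P_n$, we finally replace $q$ by its greatest common divisor with $f(p_1,\dots,p_n)$. The encoded real points then lie in $V$ in all cases. In the case analysed, they include all the points $x^*$. Every connected component of $V$ contains a connected component of the real zero set of some $g\mid G$, so the lemma follows.
\end{proof}

Theorem \ref{test} and Lemma \ref{trial} together give the main result.

\begin{theorem}\label{main}
There is a deterministic Turing machine with the following property. Let $n,\delta\ge2$. Let $0\ne f\in\Z[X_1,\dots,X_n]$ have degree at most $d$, coefficients of at most $H$ bits and real polar degree $\mu^*(f)\le\delta$. From these bounds and a straight-line program of length $L$ for $f$, the machine encodes a finite subset of $V=\{x\in\R^n\mid f(x)=0\}$ that meets every connected component of $V$. Its running time is
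\[
(dHL)^{O(1)}\cdot\min\big\{(n\delta)^{O(\log\log n\delta)},\ 2^{O(n)}\delta^{O(1)}\big\}.
\]
A probabilistic variant runs in time $(ndHL\delta)^{O(1)}$ and uses $O(\log(n\delta)\log\log(n\delta))$ random bits. Its output always lies in $V$, and with probability at least $1/2$ it meets all connected components.
\end{theorem}

\begin{proof}
Let $P$ be square-free with $\mu(P)\le\delta':=2D^2$. Draw $v$ and $p$ from a test sequence for the bound $3\delta'^2$. By Lemma \ref{calc}(i), the highest form of $P$ is non-zero at $v$ with probability at least $9/10$. If so, and if $P$ is not constant, then $(p,v)$ is transversal to $P$ unless $p$ is a zero of
\[
P(X)\cdot\Res_s\big(P(X+sv),\ \partial_sP(X+sv)\big).
\]
By Lemma \ref{calc}(ii), applied in coordinates having $v$ as an axis, this polynomial has polar degree at most $3\delta'^2$. So $(p,v)$ is transversal with probability at least $4/5$.

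By (\ref{omega}), this applies to both $G$ and $\Omega$. Hence at least three fifths of the quadruples
\[
(p,v,u^*,\nu)\in\mathcal T(n,3\delta'^2)^2\times\mathcal T(2n+1,3\delta'^2)^2
\]
satisfy the hypothesis of Lemma \ref{trial}. The deterministic machine runs that procedure on all quadruples, with the cheaper version of Theorem \ref{test}, and concatenates the outputs. The probabilistic machine runs it on one almost uniformly chosen quadruple, with version (b). As $\delta'=(n\delta)^{O(1)}$, the bounds follow.
\end{proof}

\begin{remark}\rm
(i) By Proposition \ref{compare}, Theorem \ref{main} applies to the hypersurfaces of \cite[Theorem 12]{BGHM} with $\delta=(n+d)\delta^*$, in whatever coordinates they are given. Factors of $f$ without real zeros may have exponentially large polar degree without affecting the bound. Thom encodings of the real roots can be added in polynomial time \cite{BPR}.

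(ii) The machine also decides whether $V$ is empty.

(iii) One always has $\mu^*(f)\le nd^n$. So in the worst case the second bound is $(HL)^{O(1)}d^{O(n)}$ for $d\ge2$, the same as for the classical deterministic algorithms.

(iv) The only superpolynomial ingredient is the length of the test sequence. A version of Theorem \ref{test} computable in time $(n\delta)^{O(1)}$ would make the deterministic algorithm polynomial for all $n$.
\end{remark}

\end{document}
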